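\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{myque}[mydef]{Question}
\newtheorem{mysetup}[mydef]{Setup}
\newtheorem{myconv}[mydef]{Convention}
\theoremstyle{remark}
\newtheorem{myrem}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{mycol}[mydef]{Corollary}
\newtheorem{mysen}[mydef]{Theorem}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{myfact}[mydef]{Fact}
\newtheorem{myclaim}{Claim}[mydef]
\newtheorem{mysenx}{Theorem}
\renewcommand{\themysenx}{\Alph{mysenx}}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dec}{dec}
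\newcommand{\dA}{\mathbb{A}}
\newcommand{\dB}{\mathbb{B}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dD}{\mathbb{D}}
\newcommand{\dJ}{\mathbb{J}}
\newcommand{\dL}{\mathbb{L}}
\newcommand{\dM}{\mathbb{M}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\dT}{\mathbb{T}}
\newcommand{\dX}{\mathbb{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\uhr}{\mathbin{\upharpoonright}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\SCH}{\mathsf{SCH}}
\newcommand{\AP}{\mathsf{AP}}
\newcommand{\s}{\subseteq}
\newcommand{\cat}{{}^\curvearrowright}
\newcommand{\forces}{\Vdash}
\newcommand{\tle}{\trianglelefteq}

\title{Approachability can fail everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

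\begin{document}

\begin{abstract}
Starting from a Vop\v enka cardinal, we construct a model of $\ZFC$ in which Shelah's approachability property $\AP_\kappa$ fails for every uncountable cardinal $\kappa$, regular or singular. In this model $\aleph_1$ is the only successor cardinal that carries a special Aronszajn tree. This settles the form for special trees of a question of Foreman and Magidor, and it extends to all uncountable cardinals a theorem of Jakob and Poveda about singular cardinals.
\end{abstract}

\maketitle

\section{Introduction}

K\H onig's lemma says that an infinite tree with finite levels has an infinite branch. Aronszajn discovered that its analogue at $\aleph_1$ is false. His tree is moreover \emph{special}: it is a union of countably many antichains. Whether some version of this construction works above $\aleph_1$ is one of the oldest themes of combinatorial set theory. Specker \cite{Specker} built a special $\kappa^+$-Aronszajn tree (a $\kappa^+$-tree which is a union of $\kappa$ antichains) whenever $\kappa^{<\kappa}=\kappa$. Jensen \cite{Jensen} showed that such a tree exists exactly when the weak square principle $\square^*_\kappa$ holds, and that this is always the case in $L$. In the other direction, Mitchell \cite{Mitchell} used large cardinals to produce models with no special $\aleph_2$-Aronszajn trees and, together with Silver, models with no $\aleph_2$-Aronszajn trees at all.

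Shelah \cite{Shelah} isolated a consequence of $\square^*_\kappa$, the \emph{approachability property} $\AP_\kappa$. It says that the approachability ideal $I[\kappa^+]$ is improper. The principle $\AP_{\omega}$ is a theorem of $\ZFC$, and one would like to know whether $\ZFC$ proves that the phenomenon recurs anywhere.

\begin{myque}[Foreman, Magidor]\label{que: FM}
Is it consistent that no regular cardinal above $\aleph_1$ carries an Aronszajn tree?
\end{myque}

\begin{myque}\label{que: special}
Is it consistent that there is no special $\kappa^+$-Aronszajn tree for any uncountable $\kappa$? More strongly, can $\AP_\kappa$ fail for all uncountable $\kappa$?
\end{myque}

Question~\ref{que: special} is the subject of Unger's paper \cite{Unger}, and it already contains many of the difficulties of Question~\ref{que: FM}. By Specker's theorem, a model for it must violate the $\GCH$ everywhere, which was first achieved by Foreman and Woodin \cite{FW}. In particular the $\SCH$ must fail at each singular strong limit $\nu$. The classical methods for this add a $\square^*_\nu$-sequence, and it was Gitik and Sharon \cite{GitikSharon} who first obtained the failure of both $\SCH$ and $\AP$ at a single cardinal.

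Progress has come along two lines. The first treats all cardinals in an initial interval \cite{Abraham,CF,MagShe,Neeman}. Unger \cite{Unger} obtained the failure of $\AP_\kappa$ for $\aleph_1\le\kappa\le\aleph_{\omega^2+2}$, with $\aleph_{\omega^2}$ strong limit. Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{CHMNSU} obtained the tree property at the successors of the same cardinals. The second line is global, but treats only singular $\kappa$. Ben-Neria, Lambie-Hanson and Unger \cite{BLU} made $\SCH$ and weak square fail on a club class, and Gitik \cite{GitikAP} did the same for $\SCH$ and $\AP$. Recently Jakob and Poveda \cite{JP}, building on work of Jakob and Levine \cite{JL}, constructed a model in which $\AP_\kappa$ fails for every singular $\kappa$.

We answer both parts of Question~\ref{que: special}.

\begin{mysenx}\label{ThmA}
Suppose that there is a Vop\v enka cardinal. Then in some forcing extension there is an inaccessible cardinal $\theta$ such that
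$$V_\theta\models\ZFC+\text{``$\AP_\kappa$ fails for every uncountable cardinal $\kappa$''}.$$
\end{mysenx}

\begin{mysenx}\label{ThmB}
Relative to a Vop\v enka cardinal, it is consistent that for every uncountable cardinal $\kappa$ there is no special $\kappa^+$-Aronszajn tree, $\square^*_\kappa$ fails, and the two-cardinal transfer principle $(\aleph_1,\aleph_0)\to(\kappa^+,\kappa)$ fails.
\end{mysenx}

Question~\ref{que: FM} itself is not settled here; see Section~\ref{sec: discussion}.

The proof has three ingredients. The first is a preparation which produces, at successors of singular cardinals, stationary sets of non-approachable points that survive a wide class of products of collapses. The idea of adding a diagonal sequence before collapsing comes from \cite{JL,JP}. The ideals used for this purpose in \cite{JP} are obtained by leaving gaps between the collapses. We cannot leave gaps, and we use a diagonal supercompact forcing instead.

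The second ingredient is a forcing which blows up the power of every singular strong limit below $\theta$. At the same time it collapses cardinals so that the successor of every regular cardinal is a former measurable. Its skeleton is Gitik's forcing with overlapping extenders \cite{GitikOverlap,GitikAP}, in the style of Merimovich \cite{Merimovich} (see also \cite{BHU}). Collapses were interleaved with that forcing by Jirattikansakul \cite{Jir}. To interleave them without gaps we use what we call \emph{guided embeddings}. These are small extenders that come with a generic for the upper part of the image of the collapse. The lower part has no such generic, and at limit stages it causes additional collapsing. We control this by collapsing along thinner and thinner sets of measurable cardinals.

In the resulting extension $\AP_\mu$ still holds for regular $\mu$, because the collapses are Levy collapses of the ground model. The third ingredient is to pass to a submodel with the same cardinals. This submodel sees each collapsing function only after its values have been decoded using other generic sets. It is a form of Mitchell's collapse \cite{Mitchell}. We analyze it by a counting argument that needs no information about quotients of the extender-based forcing, and this is what handles the double successors of strong limits.

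Section~\ref{sec: prelim} contains preliminaries. The three ingredients occupy Sections~\ref{sec: prep}, \ref{sec: main} and \ref{sec: everywhere}, and the last of these ends with the proofs of Theorems~\ref{ThmA} and~\ref{ThmB}. Section~\ref{sec: discussion} lists some open questions.

\section{Preliminaries}\label{sec: prelim}

\subsection{Notations and conventions}
We write $p\le q$ when $p$ is the stronger condition, and we allow preorders. Products have full support unless we say otherwise. We write $f[A]$ for the pointwise image of $A$. A \emph{Cohen poset at} a regular cardinal $\rho$ is the poset of partial functions of size ${<}\rho$ from some set into some ordinal ${\le}\rho$; an example is $\Add(\rho,\sigma)$. We take $\Coll(\mu,{<}\sigma)$ to be the ${<}\mu$-support product of the posets $({}^{<\mu}\xi,\supseteq)$ for $\xi\in[\mu,\sigma)$. For large cardinals we refer to \cite{Kanamori}.

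\subsection{Forcing}
A triple $(\dP,\le,\le_0)$ with ${\le_0}\s{\le}$ has the \emph{Prikry property} if, for each sentence of the forcing language, every condition has a $\le_0$-extension deciding it. We call $\le_0$-extensions \emph{pure}.

\begin{mydef}
A poset $\dP$ is \emph{absorbed} by $\dP'$ if for every $p\in\dP$ some condition of $\dP'$ forces that there is a $V$-generic filter on $\dP$ containing $p$. For a regular uncountable $\xi$, we say that $\dP$ \emph{factors at} $\xi$ if it is absorbed by some $\dC*\dot\dB$, where $\dC$ is ${<}\xi$-closed and $\dot\dB$ is forced to be $\xi$-cc.
\end{mydef}

To show that $\dP$ forces the failure of an upward absolute statement, we may replace $\dP$ by a poset absorbing it. If $\dP$ factors at $\xi$, then stationary subsets of $\xi$ remain stationary, and ordinals of cofinality ${\ge}\xi$ keep cofinality ${\ge}\xi$. By Easton's lemma, the product of a $\xi$-cc poset and a ${<}\xi$-closed poset factors at $\xi$. Recall also that if $\xi$ is weakly compact, then any product of fewer than $\xi$ many $\xi$-cc posets is $\xi$-cc.

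\subsection{Approachability}
Let $\vec a=\langle a_\beta\mid\beta<\lambda\rangle$ be a sequence of bounded subsets of a regular cardinal $\lambda$. An ordinal $\delta<\lambda$ is \emph{$\mu$-approachable with respect to $\vec a$} if it has an unbounded subset of order type $\mu$ all of whose proper initial segments belong to $\{a_\beta\mid\beta<\delta\}$. A set $E\s\lambda$ is in $I[\lambda]$ if, for some $\vec a$ and some club $C$, each $\delta\in E\cap C$ is $\cf(\delta)$-approachable with respect to $\vec a$. The principle $\AP_\kappa$ says that $\kappa^+\in I[\kappa^+]$.

We call a set $E\s\lambda$ \emph{$\mu$-approachable} if, for some $\vec a$ and some club $C$, each $\delta\in E\cap C$ is $\mu$-approachable with respect to $\vec a$. This property is upward absolute. To refute $\AP_\kappa$ it suffices to find a subset of $\kappa^+\cap\cof(\mu)$ which is not $\mu$-approachable in some outer model.

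A coloring $d\colon[\lambda]^2\to\tau$ is \emph{subadditive} if $d(\alpha,\gamma)\le\max\{d(\alpha,\beta),d(\beta,\gamma)\}$ for $\alpha<\beta<\gamma$. If $\nu$ is singular and $\tau=\cf(\nu)$, there is a subadditive $d\colon[\nu^+]^2\to\tau$ which is \emph{normal}, in the sense that $|\{\alpha<\beta\mid d(\alpha,\beta)\le i\}|<\nu$ for all $\beta<\nu^+$ and $i<\tau$ (see \cite{Shelah,Eisworth}). We say that $\delta$ is \emph{$d$-approachable} if $d$ is bounded below $\tau$ on $[A]^2$ for some unbounded $A\s\delta$. We will use this notion in outer models where $\tau$ need not be regular, so we recall the proof of the next fact.

\begin{myfact}[Shelah \cite{Shelah}]\label{fact: Shelah}
Let $d\colon[\lambda]^2\to\tau$ be subadditive.
\begin{enumerate}
\item If $\cf(\delta)>\tau$ and $\delta$ is $d$-approachable, then every unbounded subset of $\delta$ has an unbounded subset on which $d$ is bounded.
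\item Suppose that $\lambda=\nu^+$, that $\mu>\tau$ is regular and that $2^\mu<\nu$. If $E\s\nu^+\cap\cof(\mu)$ is stationary and $\mu$-approachable, then it has a $d$-approachable point.
\end{enumerate}
\end{myfact}

\begin{proof}
(1) Let $A$ be a witness and let $X\s\delta$ be unbounded. For $i<\cf(\delta)$ choose $\alpha_i<\xi_i<\alpha_i'$, above all earlier choices and cofinal in $\delta$, with $\alpha_i,\alpha_i'\in A$ and $\xi_i\in X$. Thin out so that $d(\alpha_i,\xi_i)$ and $d(\xi_i,\alpha'_i)$ are constant. For $i<k$ apply subadditivity to $\xi_i<\alpha_i'<\alpha_k<\xi_k$.

(2) Take $M\prec(H(\Theta),\in,\lhd)$, where $\lhd$ is a well-ordering, such that $M$ contains $d$, $\mu$ and the witnesses for $E$, and $\delta=M\cap\nu^+\in E$. Let $\langle\beta_i\mid i<\mu\rangle$ be increasing and cofinal in $\delta$, with its proper initial segments in $M$. Let $M_i$ be the $\lhd$-least elementary submodel of $H(\nu^{++})$ of size $2^\mu$ which is closed under $\mu$-sequences, contains $d$ and $\beta_i$, and includes $M_k$ for $k<i$. Then $M_i\in M$, so $M_i\cap\nu^+\s\delta$. By elementarity we can choose $\alpha_i\in M_i\cap\nu^+$, above $\beta_i$ and the earlier $\alpha_k$, such that $d(\alpha_k,\alpha_i)=d(\alpha_k,\delta)$ for all $k<i$. Finally, thin out so that $d(\alpha_k,\delta)$ is constant.
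\end{proof}

\begin{mylem}\label{lemma: Knaster}
Let $d\colon[\nu^+]^2\to\tau$ be subadditive, let $\mu>\tau$ be regular and let $\dB$ be $\mu$-Knaster. Suppose that $E\s\nu^+\cap\cof(\mu)$ has no $d$-approachable points. Then this remains true in $V^{\dB}$. If moreover $E$ is stationary and $2^\mu<\nu$, then $E$ is not $\mu$-approachable in $V^\dB$.
\end{mylem}

\begin{proof}
Suppose that $b$ forces $\dot A$ to be unbounded in some $\delta\in E$. Choose $b_i\le b$ and an increasing cofinal sequence $\langle\alpha_i\mid i<\mu\rangle$ in $\delta$ with $b_i\forces\alpha_i\in\dot A$. Thin out so that the $b_i$ are pairwise compatible. If $b$ forces a bound for $d$ on $[\dot A]^2$, then $d$ has this bound on the $\alpha_i$. This gives the first assertion.

Suppose that $b$ forces $E$ to be $\mu$-approachable via $\langle\dot a_\beta\mid\beta<\nu^+\rangle$. We may assume that the club is in $V$ and that each $\dot a_\beta$ has size ${<}\mu$. Cover $\dot a_\beta$ by a set $x_\beta\in V$ of size ${<}\mu$, and let $\vec a'\in V$ list all subsets of all the $x_\beta$. For club many $\delta$, all subsets of $x_\beta$ for $\beta<\delta$ are listed before $\delta$. For $\delta\in E$ in both clubs, choose $b_i$ and $\alpha_i$ as above for a witness $\dot A$, with $b_i\forces\dot A\cap\alpha_i=\dot a_{\beta_i}$ for some $\beta_i<\delta$. After thinning out, $\{\alpha_k\mid k<i\}\s x_{\beta_i}$. So $E$ is $\mu$-approachable in $V$, contrary to Fact~\ref{fact: Shelah}(2).
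\end{proof}

\section{Indestructibly non-approachable points}\label{sec: prep}

\subsection{Diagonal forcings}

\begin{mydef}
A \emph{stem forcing} is a poset with a largest element, together with a function assigning a \emph{stem} to each condition, such that the Prikry property holds when $q\le_0p$ means that $q\le p$ and the stems agree. It is \emph{$\eta$-complete} if any fewer than $\eta$ conditions with the same stem have a common pure extension. It is \emph{diagonal for} a singular cardinal $\nu$ if it has at most $\nu$ stems and adds a function $c\colon\cf(\nu)\to\nu$ whose range is not covered by any ground-model set of size ${<}\nu$.
\end{mydef}

The forcing in the next lemma is a version of Sinapova's diagonal Magidor forcing \cite{Sinapova}, which generalizes that of \cite{GitikSharon}. We give a proof because we need it without assumptions on cardinal arithmetic.

\begin{mylem}\label{lemma: diagonal}
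Let $\kappa$ be supercompact, let $\eta<\kappa<\nu$ and suppose that $\cf(\nu)<\kappa$. Then there is an $\eta$-complete stem forcing which is diagonal for $\nu$.
\end{mylem}

\begin{proof}
Let $\tau=\cf(\nu)$; we may assume $\tau\le\eta$. Fix increasing regular cardinals $\nu_i\ge\kappa$, for $i<\tau$, with supremum $\nu_\tau:=\nu$. We define the \emph{points of rank $i$} by recursion on $i\le\tau$. They are pairs $a=(x_a,\langle U^a_k\mid k<i\rangle)$ such that $x_a\s\nu_i$ and $\kappa_a:=x_a\cap\kappa$ is an inaccessible cardinal above $\eta$. Write $b\prec a$ if $b$ has smaller rank, $x_b\s x_a$ and $|x_b|<\kappa_a$. Write $B\uhr b$ for $\{c\in B\mid c\prec b\}$. We require $U^a_k$ to be a $\kappa_a$-complete ultrafilter on the points $b\prec a$ of rank $k$, such that:
\begin{enumerate}
\item[(i)] If $c\prec a$ has rank below $k$, then $c\prec b$ for almost all $b$. If $B_c\in U^a_k$ for each such $c$, then $\{b\mid\forall c\prec b\ (b\in B_c)\}\in U^a_k$.
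\item[(ii)] If $l<k$ and $B\in U^a_l$, then $B\uhr b\in U^b_l$ for almost all $b$.
\end{enumerate}
These imply:
\begin{enumerate}
\item[(iii)] If $l<k$ and $B_b\in U^b_l$ for almost all $b$, then there is $B\in U^a_l$ with $B\uhr b=B_b$ for almost all $b$.
\end{enumerate}
Indeed, let $B=\{c\mid c\in B_b\text{ for almost all }b\}$, use (i), and apply (ii) to the complement of $B$. By induction on rank, if $|x|<\kappa_a$ then there are fewer than $\kappa_a$ points $c$ with $x_c\s x$.

Let $j\colon V\to M$ be a sufficiently closed supercompactness embedding for $\kappa$. We define $U_i$ by recursion so that each $a_i=(\nu_i,\langle U_k\mid k<i\rangle)$ is a point. Given $a_i$ with $i<\tau$, put
$$a_i^*=(j[\nu_i],\langle\{j[B]\mid B\in U_k\}\mid k<i\rangle).$$
By the count just made, the points of $M$ below $a_i^*$ are exactly the $j(c)$ for $c\prec a_i$. Hence $a^*_i$ is a point in $M$, and $U_i=\{B\mid a_i^*\in j(B)\}$ satisfies (i) and (ii).

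A stem is a finite $\prec$-chain $s$ with top $a_\tau$. If the rank $k$ is missing from $s$, let $s(k)$ be the least point of $s$ of rank above $k$. A condition consists of a stem $s$ and sets $B_k\in U^{s(k)}_k$ for the missing ranks, such that $s\cup\{b\}$ is a stem for each $b\in B_k$. It is extended by adding finitely many points from the $B_k$ and shrinking the remaining sets. This poset is $\eta$-complete, and it has $\nu$ stems because $\nu_k^{<\kappa}=\nu_k$ by Solovay's theorem. By (i) and (ii), almost every $b\in B_k$ can be added to the stem. Let $c(k)=\sup(x_b)$, where $b$ is the generic point of rank $k$. If $|Y|<\nu_k$, then $\sup(x_b)\notin Y$ for $U_k$-almost all $b$. So $c$ is as required.

For the Prikry property fix $\varphi$. Call a stem \emph{positive} if some condition with this stem forces $\varphi$, \emph{negative} if one forces $\neg\varphi$, and \emph{neutral} otherwise. It suffices to show that no stem is neutral.

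Let $a=s(k)$, and suppose that $s\cup\{b\}$ is positive for $U^a_k$-almost all $b$, as witnessed by sets $B^b_l$. We claim that $s$ is positive. If $s(l)\prec a$, then $B^b_l$ has a constant value $B_l$ almost everywhere. If $s(l)=a$ and $l<k$, take $B_l$ from (iii). If $s(l)=a$ and $l>k$, let $B_l$ be the diagonal intersection of the $B^b_l$ given by (i). If $a\prec s(l)$, let $B_l$ be their intersection. Let $B_k$ be the set of $b$ for which the witness exists and all the above equalities hold. Any extension of $(s,\vec B)$ whose stem has a point $b$ of rank $k$ extends the witness for $b$. So $(s,\vec B)$ forces $\varphi$. The same holds for negative stems.

Now let $s$ be neutral. Let $B_k$ consist of those $b$ such that $s\cup\{b\}$ is a stem and every stem $t\cup\{b\}$ is neutral, where $t$ ranges over the neutral stems obtained from $s$ by adding points of rank below $k$. Fewer than $\kappa_{s(k)}$ such $t$ have the same largest point of rank below $k$. So $B_k\in U^{s(k)}_k$, by the previous paragraph and (i). Every extension of $(s,\vec B)$ then has a neutral stem, which is absurd.
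\end{proof}

\subsection{The preparation}
Let $\Omega$ be a Vop\v enka cardinal. In this section supercompactness is evaluated in $V_\Omega$. Let $\cS$ be the set of supercompact cardinals below $\Omega$ which are not limits of supercompact cardinals. Force with the reverse Easton iteration of the Laver preparations \cite{Laver} of the members $\kappa$ of $\cS$, each starting above $\sup(\cS\cap\kappa)$. This makes every $\kappa\in\cS$ indestructible under ${<}\kappa$-directed closed posets in $V_\Omega$; see \cite{Apter}. Brooke-Taylor \cite{BT} proved that a Vop\v enka cardinal $\Omega$ is preserved by every reverse Easton iteration of length $\Omega$ whose iterands have size ${<}\Omega$ and are, for each $\eta<\Omega$, eventually ${<}\eta$-directed closed. So $\Omega$ is still Vop\v enka. Call the resulting model $V_0$, and work in it.

For $\kappa\in\cS$ let $\ell_\kappa\colon\kappa\to V_\kappa$ be given by Laver's recursion from a well-ordering of $V_\kappa$. The recursion takes place inside $V_\kappa$. Hence $\ell_\kappa$ is a Laver function in every extension with the same $V_\kappa$ in which $\kappa$ is supercompact.

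\begin{mydef}
Let $\cI$ be the set of inaccessible $\alpha\in\Omega\setminus\cS$ such that, for $\kappa=\min(\cS\setminus\alpha)$:
\begin{enumerate}
\item there is a measurable cardinal in $(\sup(\cS\cap\kappa),\alpha)$, and $\ell_\kappa[\alpha]\s V_\alpha$;
\item $\ell_\kappa(\alpha)=(\bar\nu_\alpha,\dS_\alpha)$, where $\bar\nu_\alpha>\alpha$ is singular and $\dS_\alpha$ is a $(2^\alpha)^+$-complete stem forcing which is diagonal for $\bar\nu_\alpha$.
\end{enumerate}
Let $\dS$ be the set of $s\in\prod_{\alpha\in\cI}\dS_\alpha$ such that $s(\alpha)\le_01$ for all but finitely many $\alpha$, ordered coordinatewise. The stem of $s$ is the sequence of the stems of the $s(\alpha)$. We write $\dS_{<\xi}$, $\dS_{\ge\xi}$ and so on for the restrictions of $\dS$ to intervals.
\end{mydef}

By Lemma~\ref{lemma: diagonal}, $\cI$ is unbounded in each member of $\cS$. If $\xi$ is in $\cI$ or is a limit point of $\cS$, then $\dS_{<\xi}$ has at most $\xi$ stems, so it is $\xi^+$-cc. The next lemma goes back to Magidor \cite{Magidor}.

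\begin{mylem}\label{lemma: S}
\leavevmode
\begin{enumerate}
\item Let $\xi<\Omega$ and $\alpha=\min(\cI\setminus\xi)$. Then $|\dS_{<\xi}|\le2^\alpha$, and $\dS_{\ge\xi}$ is a $(2^\alpha)^+$-complete stem forcing. Hence every name for a subset of $2^\alpha$ can be reduced to an $\dS_{<\xi}$-name by a pure extension in $\dS_{\ge\xi}$.
\item Inaccessible limit points of $\cS$ remain inaccessible, and measurable ones remain measurable.
\end{enumerate}
\end{mylem}

\begin{proof}
(1) Only the Prikry property needs an argument. Fix $s$ and $\varphi$. For each coordinate $\beta$ choose $s^*(\beta)\le_0s(\beta)$ deciding all the statements
$$\text{``there are $q\in\dot G_{\dS_\beta}$ and $w\le_0s\uhr(\beta,\Omega)$ with $r^\frown q^\frown w\forces\psi$''},$$
where $r\in\dS_{[\xi,\beta)}$ and $\psi\in\{\varphi,\neg\varphi\}$. Take $s'\le s^*$ forcing some such $\psi$, with as few non-purely extended coordinates as possible. Suppose there is such a coordinate, let $\beta$ be the largest, and let $r=s'\uhr\beta$. Then $s^*(\beta)$ forces the displayed statement. By completeness a single $w\le_0s^*\uhr(\beta,\Omega)$ serves densely many $q\le s^*(\beta)$. So $r^\frown s^*(\beta)^\frown w$ forces $\psi$, contradicting minimality.

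(2) Let $\sigma$ be an inaccessible limit point of $\cS$. By (1) we need only consider $\dS_{<\sigma}$, and $\sigma$ remains a strong limit. Run the same argument for $\dS_{[\xi,\sigma)}$, with ``forces a specific bound below $\sigma$ on $\dot\zeta$'' in place of ``forces $\psi$''. It shows that a pure extension bounds any given name $\dot\zeta$ for an ordinal below $\sigma$. So $\dS_{[\xi,\sigma)}$ forces $\cf(\sigma)>2^\alpha$, and the small poset $\dS_{<\xi}$ preserves this. As $\xi<\sigma$ was arbitrary, $\sigma$ remains regular.

If $j$ is the ultrapower by a normal measure on $\sigma$, then $j(\dS_{<\sigma})=\dS_{<\sigma}\times\dS'$, and $j(s)$ has the form $(s,w)$ with $w\le_01$. Put $\dot X$ in $U$ if $(s,w)\forces\sigma\in j(\dot X)$ for some $s$ in the generic and some $w\le_01$. By (1) applied to $\dS'$, this defines a $\sigma$-complete nonprincipal ultrafilter.
\end{proof}

Let $K$ be the set of limit points of $\cS$ below $\Omega$ that are measurable in $V_0$. Let $A\s V_\Omega$ code $\cS$, $K$ and $\langle\dS_\alpha\mid\alpha\in\cI\rangle$. Let $\Xi$ be the set of $\kappa<\Omega$ such that for every $\eta\in(\kappa,\Omega)$ there are $\zeta<\Omega$ and an elementary $k\colon(V_\eta,\in,A\cap V_\eta)\to(V_\zeta,\in,A\cap V_\zeta)$ with critical point $\kappa$ and $k(\kappa)>\eta$. Since $\Omega$ is Vop\v enka, it is Mahlo and $\Xi$ is unbounded in it (\cite[\S24]{Kanamori}, \cite{BT}). Note that $\Xi\s K$.

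\begin{mysetup}\label{setup: V}
Let $\theta$ be the least inaccessible limit point of $\Xi$, and let $\lambda_0\in\Xi$ be above $\theta$. For each $\kappa\in\Xi\cap\theta$ fix an embedding $k_\kappa$ as above with $\eta=\lambda_0$. For $s\in\dS_{<\kappa}$, the condition $k_\kappa(s)$ agrees with $s$ below $\kappa$ and has trivial stems from $\kappa$ on. For each $\alpha\in\cI$ there are at most $2^\alpha$ pairs $(\kappa,s)$ with $\kappa\le\alpha$. So there is $s^*\le_01$ below all the conditions $k_\kappa(s)\uhr[\kappa,k_\kappa(\kappa))$. Let $G_\dS\ni s^*$ be $\dS$-generic. \emph{From now on $V$ denotes $V_0[G_\dS]$.}
\end{mysetup}

\begin{mylem}\label{lemma: lifted}
Let $\kappa\in\Xi\cap\theta$ and let $\rho$ be the least measurable above $\kappa$. In $V$ there is an elementary $k\colon V_{\rho+\omega}\to V_{k(\rho)+\omega}$ with critical point $\kappa$, such that $k(\kappa)>\lambda_0$ and $k(K\cap\kappa)=K\cap k(\kappa)$.
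\end{mylem}

\begin{proof}
Put $k=k_\kappa$. The set $\cI$ misses $[\kappa,\rho]$ and $[k(\kappa),k(\rho)]$. By Lemma~\ref{lemma: S}, the two rank initial segments of $V$ are the extensions of those of $V_0$ by $G_\dS\uhr\kappa$ and $G_\dS\uhr k(\kappa)$. By the choice of $s^*$, $k$ maps the first filter into the second, so it lifts.
\end{proof}

\subsection{Non-approachable points in $V$}
The next lemma adapts the key lemma of \cite[\S3]{JP}.

\begin{mylem}\label{lemma: uncovered}
Let $\alpha\in\cI$, $\bar\nu=\bar\nu_\alpha$, $\tau=\cf^{V_0}(\bar\nu)$ and $\bar\lambda=(\bar\nu^+)^{V_0}$. Then $\bar\lambda$ is regular in $V$. Let $\dQ\in V$ be closed under decreasing sequences of length at most $\tau$. In $V^\dQ$, every unbounded subset of $\bar\lambda$ has a proper initial segment which is not covered by any $Y\in V_0$ with $|Y|^{V_0}<\bar\nu$.
\end{mylem}

\begin{proof}
Work in $V'=V_0[G_\dS\uhr(\alpha,\Omega)]$, which has the same subsets of $\bar\lambda$ as $V_0$. The model $V$ is an extension of $V'$ by $\dS_{\le\alpha}$. This poset has at most $\bar\nu$ stems, so it is $\bar\lambda$-cc. Let $\dot c\colon\tau\to\bar\nu$ name the function added by $\dS_\alpha$. Suppose that $(s,\dot q_0)$ forces $\dot B$ to be a counterexample.

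We build names $\dot q_i$, for $i\le\tau$, which $s$ forces to be decreasing. At limits take a lower bound. Given $\dot q_i$, choose by recursion on $\beta<\bar\nu$ names $\dot q_{i,\beta}$ for extensions of $\dot q_i$, and pairwise disjoint bounded intervals $I_{i,\beta}\s\bar\lambda$, such that
$$(s,\dot q_{i,\beta})\forces\dot B\cap I_{i,\beta}\ne\emptyset.$$
To do so, name an extension of $\dot q_i$ which puts into $\dot B$ a specific ordinal above the earlier intervals, and bound this ordinal by the chain condition. Let $\dot q_{i+1}$ name $\dot q_{i,\dot c(i)}$.

Let $\delta<\bar\lambda$ be above all the intervals, and force below $(s,\dot q_\tau)$. Let $Y\in V_0$ cover $B\cap\delta$, with $|Y|^{V_0}<\bar\nu$. Then $\{\beta\mid\exists i<\tau\ (Y\cap I_{i,\beta}\ne\emptyset)\}$ covers the range of $c$. This set lies in $V'$, hence in $V_0$, and has size ${<}\bar\nu$ there. This is a contradiction.
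\end{proof}

Let $\nu<\Omega$ be a singular limit point of $K$. By Lemma~\ref{lemma: S}, $\nu$ is singular in $V_0$, and $\nu^+$ is the same in $V_0$ and $V$. Let $\tau=\cf^{V_0}(\nu)$ and fix a normal subadditive $d\colon[\nu^+]^2\to\tau$ in $V_0$. Let $\mu\in K\cap(\tau,\nu)$ and let $\mu'$ be the next member of $K$.

\begin{mydef}
A product $\prod_{i\le\tau}\dD_i\in V_\Omega$ is \emph{$(\mu,\nu)$-graded} if there is an increasing sequence $\langle\sigma_i\mid i<\tau\rangle\in V_0$ of members of $K\cap(\mu',\nu)$, cofinal in $\nu$, with the following property. Put $\sigma_i^-=\sup(\{\mu'\}\cup\{\sigma_k\mid k<i\})$. Then $\dD_i$ is ${<}\sigma_i^-$-directed closed for $i\le\tau$, and $\sigma_i$-cc for $i<\tau$.
\end{mydef}

For each $i<\tau$, a graded poset is the product of a $\sigma_i$-cc poset and a ${<}\sigma_i$-closed one. So it preserves $\nu$. It also preserves $\nu^+$, which would otherwise get cofinality below some $\sigma_i$.

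\begin{mysen}\label{theorem: indestructible}
There is a set $E\s\nu^+$ such that, in $V$:
\begin{enumerate}
\item every $\delta\in E$ has cofinality in $(\mu,\mu')$ and is not $d$-approachable in any ${<}\mu$-closed forcing extension;
\item $E$ is stationary in every extension by a $(\mu,\nu)$-graded poset.
\end{enumerate}
\end{mysen}

\begin{proof}
Let $\kappa<\kappa'$ be the first two members of $\cS$ above $\mu$; both are below $\mu'$. In $V_0$, let $X$ be the set of $x\in\mathcal P_\kappa(\nu^+)$ such that $\alpha:=x\cap\kappa\in\cI\setminus\mu$, $\cf(\bar\nu_\alpha)=\tau$, $\otp(x)=\bar\nu_\alpha^+$, and
$$|\{\xi\in x\cap\beta\mid d(\xi,\beta)\le i\}|<\bar\nu_\alpha\quad\text{for all }\beta\in x\text{ and }i<\tau.$$
Let $E=\{\sup(x)\mid x\in X\}$.

(1) The assertion about cofinalities follows from Lemma~\ref{lemma: uncovered}. Suppose that $\sup(x)$ is $d$-approachable in a ${<}\mu$-closed extension. By Fact~\ref{fact: Shelah}(1), $d$ is bounded on an unbounded $B\s x$. Each proper initial segment of $B$ is then covered by one of the displayed sets. Applying the transitive collapse of $x$, we contradict Lemma~\ref{lemma: uncovered}.

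(2) Work in $V_0$. Let $s_0\in\dS$ force that $\prod_{i\le\tau}\dot\dD_i$ is graded via $\langle\sigma_i\mid i<\tau\rangle$, and let $(s_0,t_0)$ force that $\dot C$ is a club in $\nu^+$. By Lemma~\ref{lemma: S} we may replace $\dS$ by $\dS_{<\Lambda}$ for some $\Lambda<\Omega$. Call $s\le_0s_0$ \emph{$i$-pure} if it agrees with $s_0$ below $\sigma_i^-$. Any $\sigma^-_i$ many $i$-pure conditions have an $i$-pure lower bound. Let $\dT_i$ be the set of names for elements of $\dot\dD_i$, with $\dot q'\preceq\dot q$ if some $i$-pure condition forces $\dot q'\le\dot q$. By the maximum principle, $\dT_i$ is ${<}\sigma_i^-$-directed closed.

\begin{myclaim}
For $i<\tau$, $\dT_i$ is $\sigma_i$-cc.
\end{myclaim}

\begin{proof}[Proof of claim]
Let $\langle\dot q_\xi\mid\xi<\sigma_i\rangle$ be an antichain. For $\xi<\zeta$ choose an $i$-pure $s_{\xi\zeta}$ which reduces the statement ``$\dot q_\xi$ and $\dot q_\zeta$ are compatible'' to $\dS_{<\sigma_i^-}$. It cannot force this statement. So there is $r_{\xi\zeta}\le s_0\uhr\sigma_i^-$ such that $r_{\xi\zeta}$ and $s_{\xi\zeta}$ together force $\dot q_\xi\perp\dot q_\zeta$.

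Fix a normal measure on $\sigma_i$. For each $\alpha\in\cI\cap[\sigma_i^-,\sigma_i)$ take a set of measure one which is homogeneous for $(\xi,\zeta)\mapsto s_{\xi\zeta}(\alpha)$, and for $\zeta\mapsto s_{\xi\zeta}(\alpha)$ whenever $\xi\le\alpha$. Let $B$ be a measure one subset of the diagonal intersection of these sets, on which $r_{\xi\zeta}$ has a constant value $r$. For pairs from $B$, $s_{\xi\zeta}(\alpha)$ takes at most $\alpha$ values, and this is trivially so for $\alpha\ge\sigma_i$ as well. By completeness these $s_{\xi\zeta}$ have an $i$-pure lower bound. Together with $r$, it forces that $\{\dot q_\xi\mid\xi\in B\}$ is an antichain in $\dot\dD_i$, a contradiction.
\end{proof}

Thus $\dT=\prod_{i\le\tau}\dT_i$ is ${<}\mu'$-directed closed and preserves $\nu$ and $\nu^+$. We identify its elements with names for elements of $\prod_{i\le\tau}\dot\dD_i$. Let $G_\dT\ni t_0$ be generic over $V_0$, and work in $V_0[G_\dT]$, where $\kappa$ and $\kappa'$ are supercompact. By Lemma~\ref{lemma: diagonal} applied to $\kappa'$, there is a $(2^\kappa)^+$-complete stem forcing $\dS^*$ which is diagonal for $\nu$. If $j$ is a sufficiently closed supercompactness embedding for $\kappa$ with $j(\ell_\kappa)(\kappa)=(\nu,\dS^*)$, then $j[\nu^+]\in j(X)$. So $X$ is stationary.

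For each $\xi<\nu^+$ there are $t^\xi\in G_\dT$, a $0$-pure $s^\xi$ and $h(\xi)<\nu^+$ such that
$$(s^\xi,t^\xi)\forces\dot C\cap(\xi,h(\xi))\ne\emptyset.$$
This is a density argument. Given $t\preceq t_0$, name an extension of $t$ which puts into $\dot C$ a specific ordinal $\dot\zeta>\xi$. A pure extension above $\nu$ reduces $\dot\zeta$ to an $\dS_{<\nu}$-name, and the $\nu^+$-cc bounds it.

Take $x\in X$ closed under $h$. As $|x|<\kappa$, the choices made for $\xi\in x$ form a set in $V_0$. Let $t\in\dT$ be a lower bound for $t_0$ and these $t^\xi$. Let $s$ be a $0$-pure condition below these $s^\xi$ and below the witnesses for all the relations $t(i)\preceq t^\xi(i)$ and $t(i)\preceq t_0(i)$. Then $(s,t)\le(s_0,t_0)$, and $(s,t)$ forces $\sup(x)\in\dot C\cap E$.
\end{proof}

\section{The main forcing}\label{sec: main}

Throughout this section we work in $V$.

\subsection{The collapses}
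Define a decreasing sequence of sets by
$$K_\gamma=\{\sigma\in K\mid\sigma=\sup(K_\alpha\cap\sigma)\text{ for all }\alpha<\gamma\}.$$
Thus $K_0=K$, and $K_\gamma\cap(\xi+1)$ is determined by $K\cap(\xi+1)$. By induction and reflection, each $\kappa\in\Xi$ belongs to $K_\gamma$ for all $\gamma\le\kappa$.

Let $\rho_0=\omega$. For $\alpha<\theta$, let $\kappa_\alpha$ be the least member of $\Xi$ above $\rho_\alpha$, and let $\rho_{\alpha+1}$ be the least measurable above $\kappa_\alpha$. For limit $\gamma<\theta$ let $\nu_\gamma=\sup_{\alpha<\gamma}\rho_\alpha$ and $\rho_\gamma=\nu_\gamma^+$. The cardinal $\nu_\gamma$ is singular, by the minimality of $\theta$. Note that $\alpha<\rho_\alpha$ for $\alpha<\theta$, and that all these sequences lie in $V_0$. Put $\rho_\theta=\theta$.

The \emph{$\alpha$-nodes} are $\rho_\alpha$, the regular cardinals in the closure of $K_\alpha\setminus\rho_\alpha$, and the successors of the singular cardinals in this closure. Let $\dL_\alpha[\xi,\zeta)$ be the Easton product of the posets $\Coll(\mu,{<}\min(K_\alpha\setminus(\mu+1)))$ over the $\alpha$-nodes $\mu\in[\xi,\zeta)$.

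A \emph{node of block $\alpha$} is an $\alpha$-node in $[\rho_\alpha,\kappa_\alpha]$, and a \emph{node} is a node of some block. The nodes will be the regular cardinals of the final model. For a node $\mu$ let $\mu^*$ be the next node; in particular $\kappa_\alpha^*=\rho_{\alpha+1}$. Put
$$\dL_\alpha=\dL_\alpha[\rho_\alpha,\kappa_\alpha)\times\Coll(\kappa_\alpha,{<}\rho_{\alpha+1}),\qquad\dQ_\alpha=\dL_\alpha\times\Add(\rho_\alpha,\rho_{\alpha+1}^*).$$
Then $\dQ_\alpha$ is ${<}\rho_\alpha$-directed closed and $\rho_{\alpha+1}$-Knaster. Let $Z_\alpha=V_\zeta$, where $\zeta$ is the least inaccessible above $\rho^*_{\alpha+1}$. Then $\dQ_\alpha\in Z_\alpha\in V_{\kappa_{\alpha+1}}$.

A \emph{$\gamma$-cut} is a Mahlo cardinal above $\rho_\gamma$ which either exceeds $\kappa_\gamma$ or is a limit point of $K_\alpha$ for every $\alpha<\gamma$. If $\mu$ is a node of block $\gamma$, then $\mu^*$ is a measurable $\gamma$-cut, so the $\gamma$-cuts are stationary in $\mu^*$. The usual $\Delta$-system argument gives the following.

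\begin{myfact}\label{fact: Delta}
Let $\xi$ be Mahlo. Consider a product of fewer than $\xi$ posets, each of which is a Cohen poset at a cardinal below $\xi$, or has the form $\dL_\alpha[\eta,\zeta)$ with $\zeta\le\xi$ in the closure of $K_\alpha$. This product is $\xi$-Knaster, and it remains so after ${<}\xi$-closed forcing.\qed
\end{myfact}

\subsection{Guided embeddings}

\begin{mydef}\label{def: guided}
Let $\alpha<\theta$ and $\rho_{\alpha+1}<\lambda\in K_\alpha$. A \emph{guided embedding of index $\alpha$ and height $\lambda$} is a triple $(j,N,H)$ such that:
\begin{enumerate}
\item $N$ is transitive and $j\colon Z_\alpha\to N$ is elementary with critical point $\kappa_\alpha$;
\item $\lambda<j(\kappa_\alpha)$, $V_\lambda\in N$ and $j(K\cap\kappa_\alpha)\cap(\lambda+1)=K\cap(\lambda+1)$;
\item $N$ is closed under sequences of length ${<}\rho_{\alpha+1}$, and each element of $N$ belongs to $j(x)$ for some $x$ of size ${<}\rho_{\alpha+1}$;
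\item $H$ is an $N$-generic filter on $\dL'$, where $j(\dL_\alpha)=\dL_\alpha[\rho_\alpha,\lambda)\times\dL'$ is the factorization given by (2).
\end{enumerate}
Its \emph{guided poset} $\dR$ is the set of $q\in j(\dQ_\alpha)$ whose $\dL'$-part lies in $H$.
\end{mydef}

So $\dR$ is the product of $\dL_\alpha[\rho_\alpha,\lambda)$, the filter $H$, and a Cohen poset at $\rho_\alpha$. By (3) and genericity, any fewer than $\rho_{\alpha+1}$ members of $H$ have a lower bound in $H$. Hence $\dR$ is ${<}\rho_\alpha$-directed closed. By (4),
\begin{equation}\label{eq: guided}
\text{if $D\in N$ is dense open in $j(\dQ_\alpha)$, then $D\cap\dR$ is dense in $\dR$.}
\end{equation}

\begin{mylem}\label{lemma: guided exist}
For all $\alpha<\theta$ and $z\in H(\lambda_0^+)$ there is a guided embedding $(j,N,H)\in H(\lambda_0^+)$ of index $\alpha$ and height $\lambda_0$ with $z\in j(V_{\kappa_\alpha})$.
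\end{mylem}

\begin{proof}
Let $\rho=\rho_{\alpha+1}$ and let $k$ be given by Lemma~\ref{lemma: lifted} for $\kappa_\alpha$. Take $X\prec H(\Theta)$ of size $\lambda_0$, closed under sequences of length ${<}\lambda_0$, which contains $k$ and includes the transitive closure of $\{z,V_{\lambda_0}\}$. Let $\bar X$ be its transitive collapse and $\bar k$ the image of $k$. The domain of $\bar k$ is still $V_{\rho+\omega}$.

Let $j\colon Z_\alpha\to N$ be the ultrapower by the extender derived from $\bar k$ with seeds in $\bigcup_{\xi<\rho}\bar k(V_\xi)$. Thus
$$N=\{j(f)(a)\mid\xi<\rho,\ f\colon V_\xi\to Z_\alpha,\ a\in\bar k(V_\xi)\},$$
$j$ agrees with $\bar k$ on $V_\rho$, and $j(\rho)=\sup j[\rho]$. If $\eta<\rho$ and $a_i$ is a seed for each $i<\eta$, then $\{(\bar k(i),a_i)\mid i<\eta\}$ is a seed, by the closure of $\bar X$. So $N$ is well-founded and closed under sequences of length ${<}\rho$. This gives (1)--(3). Also $|N|=\lambda_0$ and $z\in j(V_{\kappa_\alpha})$.

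The part of $\bar k(\dL_\alpha)$ from $\lambda_0$ on is ${<}\lambda_0$-closed in $\bar X$, hence in $V$. Since $|\bar X|=\lambda_0$, it has an $\bar X$-generic filter $\bar H$. Let $H=\bar H\cap\dL'$. By the $j(\rho)$-cc, a maximal antichain of $\dL'$ in $N$ is contained in $j(\dL_\alpha\cap V_\xi)$ for some inaccessible $\xi\in(\kappa_\alpha,\rho)$. It therefore lies in $\bar X$. It remains maximal in the larger poset, because $\dL_\alpha\cap V_\xi$ is a factor of $\dL_\alpha$. So $H$ meets it.
\end{proof}

Fix a guided embedding of index $\alpha$, and let $b\s N$ have size $\xi<\rho_{\alpha+1}$. Enumerate $b$ as $\langle b_i\mid i<\xi\rangle$. The function $j(i)\mapsto b_i$ belongs to $N$. Used as a seed, it induces a $\kappa_\alpha$-complete ultrafilter on the partial functions from $\xi$ to $Z_\alpha$, which by (3) contains a set of size ${<}\rho_{\alpha+1}$. Copy it to an ultrafilter $\cU(b)$ on the partial functions $\pi$ from $b$ to $Z_\alpha$. This does not depend on the enumeration; it is the usual measure with seed $(j\uhr b)^{-1}$. We use the following standard properties.
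\begin{itemize}
\item If $b\s b'$, then $\pi\mapsto\pi\uhr b$ projects $\cU(b')$ to $\cU(b)$.
\item Each $Z_\alpha$-valued function of $\pi$ represents an element of $N$, and \L o\'s's theorem holds. The function $\pi\mapsto\pi(a)$ represents $a\in b$, and the constant function $x$ represents $j(x)$.
\end{itemize}
Let
$$\textstyle Y_\alpha=\rho_\alpha\cup\bigcup_{\delta<\alpha}Z_\delta\cup\{\kappa_\alpha,\ K\cap\kappa_\alpha,\ \dQ_\alpha,\ \langle\kappa_\delta\mid\delta<\alpha\rangle\},$$
a set of size ${<}\kappa_\alpha$. An \emph{object} is an elementary embedding $\pi$ into $Z_\alpha$ whose domain is an elementary submodel of $N$ of size ${<}\kappa_\alpha$, such that $\pi(j(x))=x$ for all $x\in Y_\alpha$. If $j[Y_\alpha]\s b\prec N$, then $\cU(b)$-almost every $\pi$ is an object. An object is the identity on $Z_\delta$ for $\delta<\alpha$, and
\begin{equation}\label{eq: small}
\text{if $x\in\dom(\pi)$ and $|x|<\rho_\alpha$, then $x\s\dom(\pi)$ and $\pi(x)=\pi[x]$.}
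\end{equation}

\subsection{The poset}

\begin{mydef}\label{def: segment}
Let $\beta<\gamma\le\theta$. A \emph{system on $[\beta,\gamma)$} is a tuple
$$\cE=(\lambda,\langle(j_\alpha,N_\alpha,H_\alpha)\mid\beta<\alpha<\gamma\rangle)$$
such that $\rho_\gamma<\lambda\in K_\gamma$, the $\alpha$th entry is a guided embedding of index $\alpha$ and height $\lambda$, and $\cE\uhr\alpha\in j_\alpha(V_{\kappa_\alpha})$. Write $\dR_\alpha$ and $\cU_\alpha(b)$ for the associated posets and ultrafilters. A \emph{segment on $[\beta,\gamma)$} is a tuple
$$u=(\cE,\langle f_\alpha\mid\beta\le\alpha<\gamma\rangle,\langle q_\alpha,b_\alpha,A_\alpha\mid\beta<\alpha<\gamma\rangle),$$
where $\cE$ is a system on $[\beta,\gamma)$ and:
\begin{enumerate}
\item $f_\alpha$ is a partial function from $\lambda$ to $\kappa_\alpha$ of size ${<}\rho_{\alpha+1}$, and $q_\alpha\in\dR_\alpha$;
\item $\dom(f_\alpha)\s b_\alpha\s N_\alpha$ and $A_\alpha\in\cU_\alpha(b_\alpha)$, with $|b_\alpha|,|A_\alpha|<\rho_{\alpha+1}$;
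\item each $\pi\in A_\alpha$ is an object whose domain contains $q_\alpha$ and $u\uhr\alpha$.
\end{enumerate}
Here $u\uhr\alpha$ is the restriction of $u$ to $[\beta,\alpha)$. We put $u'\le_0u$ if the systems are equal, $f'_\alpha\supseteq f_\alpha$, $q'_\alpha\le q_\alpha$, and $(b'_\alpha,A'_\alpha)$ \emph{refines} $(b_\alpha,A_\alpha)$. The last clause means that $b'_\alpha\supseteq b_\alpha$ and $\pi\uhr b_\alpha\in A_\alpha$ for all $\pi\in A'_\alpha$.
\end{mydef}

\begin{myrem}\label{rem: absolute}
By the closure of $N_\alpha$, every segment with system $\cE\uhr\alpha$ belongs to $j_\alpha(V_{\kappa_\alpha})$. The definitions of system, segment and $\le_0$ on $[\beta,\alpha)$ refer only to $V_\lambda$, to $K\cap(\lambda+1)$, to parameters from $Y_\alpha$, and to sets of size ${<}\rho_\alpha$ built from the $N_\delta$ and $Z_\delta$ with $\delta<\alpha$. So $N_\alpha$ evaluates them correctly for $\cE\uhr\alpha$, using $j_\alpha(K\cap\kappa_\alpha)$ in place of $K$. Likewise $Z_\alpha$ evaluates them correctly for members of $V_{\kappa_\alpha}$.
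\end{myrem}

Let $u\uhr[\alpha,\gamma)$ be the segment on $[\alpha,\gamma)$ obtained by discarding the earlier data; it keeps $f_\alpha$, but not $q_\alpha,b_\alpha,A_\alpha$. If $w$ is a segment on $[\alpha,\gamma)$ and $e$ is a partial function from $\lambda$ to $\kappa_\alpha$, then $w\oplus e$ is the result of replacing $f_\alpha$ by $e\cup f_\alpha\uhr(\lambda\setminus\dom(e))$.

\begin{mydef}
A \emph{condition on $[\beta,\gamma)$} is a sequence $p=\langle u_0,z_1,u_1,\dots,z_n,u_n\rangle$ such that, for some $\beta=\alpha_0<\dots<\alpha_{n+1}=\gamma$, each $u_k$ is a segment on $[\alpha_k,\alpha_{k+1})$, and for $1\le k\le n$ we have $z_k\in\dQ_{\alpha_k}$ and $u_{k-1}\in V_{\kappa_{\alpha_k}}$. Its \emph{support} is $\supp(p)=\{\alpha_1,\dots,\alpha_n\}$. A \emph{pure extension} of $p$ extends each $z_k$ and purely extends each $u_k$.

Let $u$ be the segment of $p$ on $[\beta',\gamma')$, let $\beta'<\alpha<\gamma'$ and let $\pi\in A_\alpha$. The \emph{one-point extension} $p\cat\pi$ is obtained by replacing $u$ with the three entries
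$$\pi(u\uhr\alpha),\qquad\pi(q_\alpha),\qquad(u\uhr[\alpha,\gamma'))\oplus(\pi\uhr\lambda).$$
A \emph{step extension} is the result of finitely many one-point extensions. We put $p'\le p$ if $p'$ is a pure extension of a step extension of $p$, and we let $\dP(p)=\{p'\mid p'\le p\}$.
\end{mydef}

\begin{mylem}\label{lemma: basic}
\leavevmode
\begin{enumerate}
\item $p\cat\pi$ is a condition.
\item If $p'\le_0p$ and $\pi'\in A'_\alpha$, then $p'\cat\pi'\le_0p\cat(\pi'\uhr b_\alpha)$. Hence $\le$ is transitive.
\item The coordinates of a step extension can be added in any order. Hence $\{p\cat\pi\mid\pi\in A_\alpha\}$ is predense below $p$.
\end{enumerate}
\end{mylem}

\begin{proof}
(1) By Remark~\ref{rem: absolute} and elementarity, $\pi(u\uhr\alpha)$ is a segment in $V_{\kappa_\alpha}$, $\pi(q_\alpha)\in\dQ_\alpha$, and $\pi$ maps ordinals below $\lambda$ into $\kappa_\alpha$. Let $w$ be the third entry, and let $\pi'\in A_{\alpha'}$ with $\alpha<\alpha'<\gamma'$. By \eqref{eq: small}, $\pi\in\dom(\pi')$. So $w\uhr\alpha'$, which is definable from $u\uhr\alpha'$, $\alpha$ and $\pi$, is in $\dom(\pi')$.

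(2) For the first two entries use the elementarity of $\pi'$. For the third, note that $\pi'$ and $\pi'\uhr b_\alpha$ have the same restriction to $\dom(f_\alpha)\s b_\alpha$.

(3) Extensions in different segments commute trivially. Let $\pi\in A_\alpha$ and $\pi'\in A_{\alpha'}$, with $\alpha<\alpha'$ in the same segment. The map $\pi'$ is elementary, and it fixes $\pi(u\uhr\alpha)$ and $\pi(q_\alpha)$, which lie in $Z_\alpha$. Therefore
$$p\cat\pi\cat\pi'=p\cat\pi'\cat\pi'(\pi).$$
By \eqref{eq: small}, every object available at $\alpha$ in $p\cat\pi'$ has the form $\pi'(\pi)$ with $\pi\in A_\alpha$.
\end{proof}

The \emph{component} of $p$ at $\alpha$ consists of $f_\alpha$ together with either $(q_\alpha,b_\alpha,A_\alpha)$ or the entry from $\dQ_\alpha$; at $\beta$ it is just $f_\beta$. We write $p'\le_0^\alpha p$ if $p'\le_0p$ and the components below $\alpha$ are equal.

\begin{mylem}\label{lemma: closure}
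Work on the interval $[\beta,\gamma)$.
\begin{enumerate}
\item Given a system, any sequences $\vec f,\vec q$ as in Definition~\ref{def: segment}(1) belong to some segment. At each $\alpha$ we can ask it to refine fewer than $\kappa_\alpha$ prescribed pairs $(b,A)$. We can also prescribe an initial segment of it, consistent with these data.
\item Let $\langle\alpha_i\mid i<\eta\rangle$ be non-decreasing, and suppose that $p_k\le_0^{\alpha_i}p_i$ for $i<k<\eta$. Suppose that $|\{i\mid\alpha_i\le\delta\}|<\max\{\rho_\delta,\rho_{\beta+1}\}$ for all $\delta\in[\beta,\gamma)$. Then there is $p$ with $p\le_0^{\alpha_i}p_i$ for all $i$. In particular, $\le_0$ is ${<}\rho_{\beta+1}$-closed and $\le_0^\alpha$ is ${<}\rho_\alpha$-closed.
\item Let $u$ be a segment and $\beta<\alpha<\gamma$. The poset $(\{v\mid v\le^\alpha_0u\},\le_0^\alpha)$ is forcing equivalent to a cone in the product, over $\delta\in[\alpha,\gamma)$, of $\dL_\delta[\rho_\delta,\lambda)$, a Cohen poset at $\rho_\delta$ and a Cohen poset at $\rho_{\delta+1}$.
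\end{enumerate}
\end{mylem}

\begin{proof}
(1) Proceed by recursion on $\alpha$. The part $u\uhr\alpha$ already built is in $N_\alpha$. Choose $b_\alpha\prec N_\alpha$ of size ${<}\rho_{\alpha+1}$ which contains $u\uhr\alpha$ and $q_\alpha$, and includes $j_\alpha[Y_\alpha]$, $\dom(f_\alpha)$ and the prescribed sets $b$. Then choose $A_\alpha$ using $\kappa_\alpha$-completeness.

(2) Below $\sup_i\alpha_i$ the components stabilize, and we keep their eventual values. At each other coordinate $\delta$ there are few enough components to take lower bounds of the $f_\delta$, and of the $q_\delta$ or the entries from $\dQ_\delta$. Now apply (1).

(3) By (1), the map $v\mapsto\langle f_\delta,q_\delta\mid\alpha\le\delta<\gamma\rangle$ is onto a cone and preserves order and incompatibility. The factors $H_\delta$ are directed, so they can be dropped.
\end{proof}

\subsection{The Prikry analysis}

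\begin{mysetup}
Fix a condition $p_0$ on $[\beta,\gamma)$, a poset $\dA$ of size ${<}\kappa_{\beta+1}$ and a ${<}\rho_\gamma$-closed poset $\dT$. We consider $\dA\times\dP(p_0)\times\dT$. Extensions in $\dA$ and $\dT$ count as pure, and we regard these posets as sitting at the coordinates $\beta$ and $\gamma$.
\end{mysetup}

A condition with $\alpha$ in its support has the form $(y,z,w)$ with $z\in\dQ_\alpha$. The \emph{lower part} $y$ lies in $\dA\times V_{\kappa_\alpha}$, so there are at most $\kappa_\alpha$ lower parts. An \emph{upper part} $w$ is a condition on $[\alpha,\gamma)$ together with an element of $\dT$. A \emph{patch} for $w$ is a partial function from $\dom(f_\alpha)$ to $\kappa_\alpha$ of size ${<}\kappa_\alpha$. There are fewer than $\rho_{\alpha+1}$ patches, so by \eqref{eq: small} $w\oplus e$ is an upper part for each patch $e$. Its pure extensions are exactly the $w'\oplus e$ with $w'\le_0w$.

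\begin{mylem}\label{lemma: settle}
Let $\beta<\alpha<\gamma$, and let $O$ be a set of triples $(y,z,w)$ which is closed under extending $z$ and purely extending $w$. Every upper part has a pure extension $w^*$ with the following property. For each lower part $y$ and each patch $e$ for $w^*$, the set $D(y,e)$ of those $z$ satisfying (a) or (b) is dense open in $\dQ_\alpha$:
\begin{enumerate}
\item[(a)] $(y,z,w^*\oplus e)\in O$;
\item[(b)] $(y,z',w')\notin O$ for all $z'\le z$ and $w'\le_0w^*\oplus e$.
\end{enumerate}
\end{mylem}

\begin{proof}
The pure order on upper parts is ${<}\rho_{\alpha+1}$-closed. Both (a) and (b) persist when $z$ is extended or $w^*$ is purely extended. For a single pair $(y,e)$, build an antichain in $\dQ_\alpha$ together with a decreasing sequence of upper parts. At each step take some $z$ incompatible with the earlier ones. Either (b) holds for $z$ and the current upper part, or we can extend both so that (a) holds. By the chain condition, we reach a maximal antichain in fewer than $\rho_{\alpha+1}$ steps.

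In this way one pure extension handles all $y$ and all patches for the current upper part. Repeat this $\kappa_\alpha$ times, taking unions of the functions $f_\alpha$ at limits. Each patch for the final $w^*$ is a patch at some earlier stage.
\end{proof}

Let $D\s\dA\times\dP(p_0)$ be open. The set of \emph{good} conditions is the least set which includes $D$ and contains $p$ whenever, for some $\alpha\in(\beta,\gamma)\setminus\supp(p)$, it contains $p\cat\pi$ for all $\pi\in A_\alpha$. By induction and Lemma~\ref{lemma: basic}, pure extensions of good conditions are good, and for each good $p$ there is a subset of $D$ of size ${<}\theta$ which is predense below $p$. Call $p$ \emph{bad} if it has no good pure extension.

\begin{mylem}\label{lemma: Prikry}
Every bad condition has a pure extension with no extension in $D$. In particular, $\dA\times\dP(p_0)$ has the Prikry property.
\end{mylem}

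\begin{proof}
The last assertion follows by taking $D=\{p\mid p\forces\varphi\}$.

\begin{myclaim}
If $p$ is bad and $\alpha\in(\beta,\gamma)\setminus\supp(p)$, there is $p'\le_0^\alpha p$ such that $p'\cat\pi$ is bad for all $\pi\in A'_\alpha$.
\end{myclaim}

\begin{proof}[Proof of claim]
Let $u$ be the segment of $p$ containing $\alpha$. Let $O$ be the set of $(y,z,w)$ such that $(y',z,w)$ is good for some $y'\le_0y$. Apply Lemma~\ref{lemma: settle} to $p\uhr[\alpha,\gamma)$. Let $w^*$ be the result and $f^*$ its function at $\alpha$. Take $b\supseteq b_\alpha\cup\dom(f^*)$. For $\cU_\alpha(b)$-almost all $\pi$, let $y_\pi$ be the lower part of $p\cat(\pi\uhr b_\alpha)$ and let $e_\pi=\pi\uhr\dom(f^*)$.

The function $\pi\mapsto D(y_\pi,e_\pi)$ represents a dense open subset of $j_\alpha(\dQ_\alpha)$. By \eqref{eq: guided}, this set contains some $q\le q_\alpha$ in $\dR_\alpha$. Enlarge $b$ so that $q\in b$. Then $\pi(q)\in D(y_\pi,e_\pi)$ for almost all $\pi$, and the same alternative of Lemma~\ref{lemma: settle} holds on some $A\in\cU_\alpha(b)$.

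Suppose it is (b). By Lemma~\ref{lemma: closure}(1) there is $p'\le_0^\alpha p$ with $q'_\alpha=q$, with $(b'_\alpha,A'_\alpha)$ refining $(b,A)$, and with $p'\uhr[\alpha,\gamma)\le_0w^*$. If $\pi'\in A'_\alpha$ and $\pi=\pi'\uhr b$, then
$$p'\cat\pi'\le_0(y_\pi,\pi(q),w^*\oplus e_\pi).$$
So $p'\cat\pi'$ is bad, as required.

Suppose it is (a). Choose $y'_\pi\le_0y_\pi$ such that $(y'_\pi,\pi(q),w^*\oplus e_\pi)$ is good. Write $y'_\pi=x_\pi{}^\frown v_\pi$, where $v_\pi\le_0\pi(u\uhr\alpha)$ and $x_\pi$ purely extends the part of $p$ before $u$. There are fewer than $\kappa_\alpha$ possibilities for $x_\pi$, so it has a constant value $x$ almost everywhere. By Remark~\ref{rem: absolute}, the function $\pi\mapsto v_\pi$ represents a segment $v\le_0u\uhr\alpha$. Form $p'\le_0p$ as before, but beginning with $x^\frown v$, and shrink $A'_\alpha$ so that $\pi'(v)=v_{\pi'\uhr b}$ on it. Then every $p'\cat\pi'$ is good. So $p'$ is good, although $p$ is bad.
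\end{proof}

Let $p$ be bad. We build $p_\alpha$ for $\beta<\alpha\le\gamma$, with $p_{\beta+1}=p$ and $p_{\alpha'}\le_0^\alpha p_\alpha$ for $\alpha<\alpha'$, so that all step extensions of $p_\alpha$ at coordinates below $\alpha$ are bad. At limits use Lemma~\ref{lemma: closure}(2); the requirement persists by Lemma~\ref{lemma: basic}(2). If $\alpha\in\supp(p)$, let $p_{\alpha+1}=p_\alpha$.

Otherwise, list the step extensions of $p_\alpha$ at coordinates below $\alpha$. There are fewer than $\rho_\alpha$ of them, and none changes the components from $\alpha$ on. For each in turn, perform it on the current condition, apply the claim, and copy the new components back using Lemma~\ref{lemma: closure}(1). By the closure of $\le_0^\alpha$ we obtain $p_{\alpha+1}$. It is as required, since a step extension can be made in increasing order.

Every extension of $p_\gamma$ is bad, and so lies outside $D$.
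\end{proof}

\begin{mycol}\label{cor: no new}
Suppose that $\dA$ is $\rho_{\beta+1}$-cc, and let $\eta<\rho_{\beta+1}$. In the extension by $\dA\times\dP(p_0)$, every subset of $\eta$ lies in $V^\dA$, and every function from $\eta$ to $\theta$ is bounded.
\end{mycol}

\begin{proof}
Given a sentence and $p\in\dP(p_0)$, use Lemma~\ref{lemma: Prikry} to build a maximal antichain in $\dA$ along with a $\le_0$-decreasing sequence below $p$. This takes fewer than $\rho_{\beta+1}$ steps. We get $p'\le_0p$ such that $(a,p')$ decides the sentence for densely many $a$. In the same way, given a name for an ordinal below $\theta$, we can make $(a,p')$ good for the set of conditions deciding it, for densely many $a$. Then $(1,p')$ bounds the name below $\theta$. Repeat either construction $\eta$ times.
\end{proof}

\begin{mylem}\label{lemma: bounding}
Suppose that $\gamma<\theta$ is a limit, that $p_0$ is a single segment and that $\beta<\alpha<\gamma$. Let $u\le_0p_0$ and $t\in\dT$, and let $\dot\zeta$ be an $\dA\times\dP(p_0)\times\dT$-name for an ordinal. Then there are $u'\le_0^\alpha u$, $t'\le t$ and a set $Y$ of size at most $\nu_\gamma$ such that $(1,u',t')\forces\dot\zeta\in Y$.
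\end{mylem}

\begin{proof}
Go through the coordinates $\delta\in[\alpha,\gamma)$ in order. At stage $\delta$ apply Lemma~\ref{lemma: settle} to the part of the current condition from $\delta$ on, with $O$ the set of conditions deciding $\dot\zeta$. Call the result $w_\delta$, and pass to a $\le_0^\delta$-extension whose part from $\delta$ on purely extends $w_\delta$. By Lemma~\ref{lemma: closure}(2) we can continue through limits and reach a final $(u',t')$.

Let $Y^\delta$ be the set of values forced for $\dot\zeta$ by conditions of the form $(y,z,w_\delta\oplus e)$, where $e$ is a patch. For fixed $y$ and $e$, different values require incompatible $z$. So $|Y^\delta|<\rho_{\delta+1}$. Let $Y=\bigcup_\delta Y^\delta$.

Let $r\le(1,u',t')$ decide $\dot\zeta$. We may assume that $\delta=\max(\supp(r))\ge\alpha$. Then $r=(y,z,w)$, where $w\le_0w_\delta\oplus e$ for some patch $e$. Take $z'\le z$ in $D(y,e)$. As $(y,z',w)$ decides $\dot\zeta$, alternative (a) holds. Hence the value forced by $r$ is in $Y^\delta$.
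\end{proof}

\subsection{The generic extension}
Using Lemma~\ref{lemma: guided exist} recursively, choose a system on $[0,\theta)$ of height $\lambda_0$, and a segment $u^*$ with this system. Let
$$\dP=\dQ_0\times\dP(u^*),$$
and let $G$ be $\dP$-generic. We count $0$ as a member of every support.

\begin{myconv}
Below a condition with $\gamma$ in its support, $\dP$ is a product $\dP_{<\gamma}\times\dQ_\gamma\times\dP_{>\gamma}$ with $|\dP_{<\gamma}|<\kappa_\gamma$. We suppress the condition from the notation, and we put $\dP_{\le\gamma}=\dP_{<\gamma}\times\dQ_\gamma$. If $\gamma=\alpha+1$, we take $\alpha$ in the support as well. Then $\dP_{<\gamma}=\dP_{\le\alpha}\times\dM_\gamma$, where $\dM_\gamma$ is the Cohen poset at $\rho_\gamma$ formed by the functions $f_\alpha$. If $\gamma$ is a limit, then $\dP_{<\gamma}=\dP_{\le\beta}\times\dP(u)$ for a segment $u$ on some $[\beta,\gamma)$.
\end{myconv}

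The poset $\dP_{\le\gamma}$ is $\rho_{\gamma+1}$-cc and has size ${<}\kappa_{\gamma+1}$. By Corollary~\ref{cor: no new}, the bounded subsets of $\rho_{\gamma+1}$ in $V[G]$ lie in $V[G_{\le\gamma}]$, and $\theta$ is inaccessible in $V[G]$.

For limit $\gamma$, the poset $\dP_{<\gamma}$ also acts above $\rho_\gamma$, through the unguided parts of the $q_\alpha$. The next lemma isolates this effect. A similar device appears in \cite[\S4]{Unger}.

\begin{mylem}\label{lemma: absorb}
Let $\xi$ be a $\gamma$-cut. Then $\dP_{<\gamma}$ is absorbed by an iteration $\dJ_\xi*\dot\dB_\xi$ with the following properties.
\begin{enumerate}
\item If $\gamma$ is a limit and the last segment of $\dP_{<\gamma}$ is on $[\beta,\gamma)$ and has height $\lambda>\xi$, then $\dJ_\xi=\prod_{\beta<\alpha<\gamma}\dL_\alpha[\xi,\lambda)$. Otherwise $\dJ_\xi$ is trivial.
\item $\dB_\xi$ is $\xi$-Knaster in every ${<}\xi$-closed extension of $V$ which contains the $\dJ_\xi$-generic.
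\end{enumerate}
\end{mylem}

\begin{proof}
If $\gamma$ is not a limit, $\dP_{<\gamma}$ is the product of a poset of size at most $\rho_\gamma$ and Cohen posets at cardinals ${\le}\rho_\gamma$, and we let $\dB_\xi=\dP_{<\gamma}$.

Let $\gamma$ be a limit. Given a $\dJ_\xi$-generic $\langle J_\alpha\mid\beta<\alpha<\gamma\rangle$, let $\dB_\xi$ be the set of $p\in\dP_{<\gamma}$ such that $q_\alpha\uhr[\xi,\lambda)\in J_\alpha$ for all $\alpha>\max(\supp(p))$. We check that $D\cap\dB_\xi$ is dense in $\dB_\xi$ for each dense $D\s\dP_{<\gamma}$ in $V$. Let $r$ force $p\in\dot\dB_\xi$. Purely extend $p$ so that $q_\alpha\uhr[\xi,\lambda)=r(\alpha)$ above its support, and then extend it to some $p'\in D$. Replace $r(\alpha)$ by $q'_\alpha\uhr[\xi,\lambda)$ above the support of $p'$. The result extends $r$ and forces $p'\in\dot\dB_\xi$. Since each $p$ is forced into $\dot\dB_\xi$ by some $r$, this proves absorption.

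Now take $\xi$ many members of $\dB_\xi$. There are at most $\nu_\gamma$ possibilities for the part before the last segment, so we may assume that it is constant. By Fact~\ref{fact: Delta} we may assume that, in the last segments, the functions $f_\alpha$, the Cohen parts of the $q_\alpha$, and the parts of the $q_\alpha$ in $\dL_\alpha[\rho_\alpha,\min\{\xi,\lambda\})$ are pairwise compatible. The remaining parts of the $q_\alpha$ lie in the filters $J_\alpha$ and $H_\alpha$. By Lemma~\ref{lemma: closure}(1), any two of the conditions have a common extension in $\dB_\xi$.
\end{proof}

In particular, let $\sigma\in K_\gamma\cap(\rho_\gamma,\kappa_\gamma]$, and let $\dL_\gamma^{\ge\sigma}$ be the part of $\dL_\gamma$ at nodes ${\ge}\sigma$. Then
\begin{equation}\label{eq: factor}
\dP_{\le\gamma}\text{ is absorbed by }(\dJ_\sigma\times\dL_\gamma^{\ge\sigma})*\dot\dB,
\end{equation}
where $\dB=\dB_\sigma\times\dL_\gamma[\rho_\gamma,\sigma)\times\Add(\rho_\gamma,\rho^*_{\gamma+1})$. The first iterand is ${<}\sigma$-closed. The second is $\sigma$-Knaster, even after further ${<}\sigma$-closed forcing.

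\begin{mylem}\label{lemma: cardinals}
Let $\mu$ be a node. In $V[G]$, every $V$-regular cardinal in $[\mu,\mu^*)$ has cofinality $\mu$. Hence the regular cardinals of $V[G]$ below $\theta$ are the nodes, and the singular ones are the $V$-singular limits of nodes. The successor of such a singular cardinal is the same in $V$ and $V[G]$.
\end{mylem}

\begin{proof}
Let $\mu>\omega$ be in block $\gamma$. It suffices to show that $\dP_{\le\gamma}$ gives no regular cardinal ${\ge}\mu$ a cofinality $\eta<\mu$. If $\mu>\rho_\gamma$, there is $\sigma\in K_\gamma$ with $\eta,\rho_\gamma<\sigma\le\mu$, and \eqref{eq: factor} applies. If $\mu=\rho_\gamma$ and $\gamma=\alpha+1$, then $\dP_{\le\alpha}$ is $\mu$-cc and $\dM_\gamma\times\dQ_\gamma$ is ${<}\mu$-closed. If $\mu=\rho_\gamma$ and $\gamma$ is a limit, then $\eta<\rho_\alpha$ for all large $\alpha<\gamma$. Apply Lemma~\ref{lemma: bounding} $\eta$ times, with $\dT=\dQ_\gamma$. It shows that each $\eta$-sequence of ordinals is covered by a set in $V$ of size $\nu_\gamma$.
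\end{proof}

\begin{mylem}\label{lemma: threads}
For each limit $\gamma<\theta$, $V[G]$ has a sequence $\langle c^\gamma_\eta\mid\eta<\rho_\gamma^*\rangle$ of distinct subsets of $\nu_\gamma$. For any $p\in G$, these sequences can be computed, uniformly in $\gamma$, from the supports and the functions $f_\alpha$ of the conditions in $G$ below $p$.
\end{mylem}

\begin{proof}
Let $\alpha<\gamma$ both be in $\supp(p)$, and list $\supp(p)\cap[\alpha,\gamma)$ as $\alpha_0<\dots<\alpha_n$. Let $F^p_\alpha$ be the partial function $f_{\alpha_0}\circ\dots\circ f_{\alpha_n}$. It can only grow under pure extensions. A one-point extension by $\pi$, in the segment starting at $\alpha_k$, replaces $f_{\alpha_k}$ in this composition by $\pi(f_{\alpha_k})\circ f$, where $f\supseteq\pi\uhr\lambda$. This extends $f_{\alpha_k}$, by \eqref{eq: small}. So $F_\alpha=\bigcup_{p\in G}F^p_\alpha$ is a partial function.

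Let $c^\gamma_\eta=\{(\alpha,F_\alpha(\eta))\mid\alpha<\gamma,\ \eta\in\dom(F_\alpha)\}$, coded as a subset of $\nu_\gamma$. The segment ending at $\gamma$ has height at least $\rho_\gamma^*$. Given distinct $\eta,\eta'<\rho^*_\gamma$, we can purely extend this segment and then extend it at some $\alpha$ by an object $\pi$ with $\eta,\eta'\in\dom(\pi)$. This forces $F_\alpha(\eta)=\pi(\eta)\ne\pi(\eta')=F_\alpha(\eta')$.
\end{proof}

\section{Failure of Approachability at every Uncountable Cardinal}\label{sec: everywhere}

\subsection{The model}
To each node $\mu>\omega$ we attach a cardinal $\chi_\mu<\mu$ and a sequence $\vec c^{\,\mu}=\langle c_\eta\mid\eta<\mu^*\rangle$ of distinct subsets of $\chi_\mu$.
\begin{itemize}
\item \textbf{Case 1:} $\mu\in(\rho_\alpha,\rho_{\alpha+1}]$. Let $\chi_\mu=\rho_\alpha$, and use the first $\mu^*$ Cohen sets added by $\dQ_\alpha$.
\item \textbf{Case 2:} $\mu=\rho_\gamma$ for a limit $\gamma$. Let $\chi_\mu=\nu_\gamma$, and use the sets $c^\gamma_\eta$.
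\end{itemize}
A \emph{code} is an ordinal, or a tuple $(\eta,x,k_0,k_1)$ where $\eta<\mu^*$, $x<\chi_\mu$ and $k_0,k_1$ are codes. Its value is defined by $\val(\zeta)=\zeta$ for ordinals $\zeta$, and
$$\val(\eta,x,k_0,k_1)=\begin{cases}\val(k_1)&\text{if }x\in c_\eta,\\ \val(k_0)&\text{otherwise.}\end{cases}$$

Suppose that $\mu$ is in block $\gamma$. Let $\Sigma_\mu$ be the set of $\gamma$-cuts in $(\mu,\mu^*)$, and let $I_\mu$ be the set of its members which are not limit points of it. For $\xi\in I_\mu$, identify $\xi$ in $V$ with the set of codes built from ordinals below $\xi$. The $\xi$th generic function of $\Coll(\mu,{<}\mu^*)$ is then a surjection $g_\xi$ from $\mu$ onto these codes. Put
$$h_\mu(\xi,i)=\val(g_\xi(i))\qquad(\xi\in I_\mu,\ i<\mu).$$
Let $h_\omega$ be the generic for $\Coll(\omega,{<}\omega^*)$. Our model is
$$W=V[\langle h_\mu\mid\mu\text{ a node}\rangle].$$

Each $h_\mu(\xi,\cdot)$ maps $\mu$ onto $\xi$. Since $V\s W\s V[G]$, Lemma~\ref{lemma: cardinals} holds with $W$ in place of $V[G]$, and $\theta$ is inaccessible in $W$.

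\subsection{Regular cardinals}

\begin{mysen}\label{theorem: regular}
In $W$, $\AP_\mu$ fails for every node $\mu>\omega$.
\end{mysen}

\begin{proof}
Let $\mu$ be in block $\gamma$. Write $\sigma=\mu^*$, $\chi=\chi_\mu$, $\Sigma=\Sigma_\mu$ and $h=h_\mu$. In $W$ we have $\sigma=\mu^+$ and $\Sigma\s\cof(\mu)$. We show that $\Sigma$ is not $\mu$-approachable there.

Write $\dP_{\le\gamma+1}=\dX\times\Coll(\mu,{<}\sigma)$, and let $\dC$ be the restriction of the second factor to the coordinates in $I_\mu$. By Lemma~\ref{lemma: threads}, all the sequences $\vec c^{\,\mu'}$, and all the $h_{\mu'}$ with $\mu'\ne\mu$, are computed from the generics for $\dX$ and $\dP_{>\gamma+1}$. Hence $W\s V[G_\dX][h][G_{>\gamma+1}]$. Apply Corollary~\ref{cor: no new} to the complete subalgebra of $\dP_{\le\gamma+1}$ generated by $G_\dX$ and $h$. It shows that all subsets of $\sigma$ in $W$ lie in $V[G_\dX][h]$. So it suffices to prove that $\dX\times\dC$ forces that $\Sigma$ is not $\mu$-approachable in $V[G_\dX][h]$. For this we may replace $\dX$ by a poset absorbing it.

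Say that a poset \emph{splits} if, for each $\xi\in\Sigma\cup\{\sigma\}$, it is equivalent to the product of a $\xi$-Knaster poset and a ${<}\xi$-closed poset.

\begin{myclaim}\label{claim: orders}
We may assume that $\dX$ factors at each $\xi\in\Sigma\cup\{\sigma\}$, and that for each $r_0\in\dX$ there are preorders $\tle_x$ for $x<\chi$, contained in $\le$ and decreasing in $x$, with the following properties on $\{r\mid r\tle_0r_0\}$.
\begin{enumerate}
\item If $y\le\chi$ and $r_{x'}\tle_xr_x$ for $x<x'<y$, then there is $r$ with $r\tle_xr_x$ for all $x<y$.
\item Let $\dT$ be ${<}\mu$-closed and let $\dot\zeta$ be an $\dX\times\dT$-name for an ordinal. For all $r$, $t$ and $x$ there are $r'\tle_xr$, $t'\le t$ and a set $Y$ of size ${<}\mu$ with $(r',t')\forces\dot\zeta\in Y$.
\item Each poset $(\{r'\mid r'\tle_xr\},\tle_x)$ splits.
\end{enumerate}
\end{myclaim}

\begin{proof}[Proof of claim]
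In Case 1, let $\mu\in(\rho_\alpha,\rho_{\alpha+1}]$ and $\xi_0=\rho_\alpha^*$, so that $\chi<\xi_0\le\mu$. Using \eqref{eq: factor} for $\dP_{\le\alpha}$ at $\xi_0$, replace $\dX$ by $\dX_0*\dot\dB$. Here $\dX_0$ is
$$\textstyle\dJ_{\xi_0}\times\dL_\alpha^{\ge\xi_0}\times\prod_{\alpha<\delta\le\gamma+1}(\dM_\delta\times\dQ_\delta)$$
with the factor $\Coll(\mu,{<}\sigma)$ omitted. This poset is ${<}\xi_0$-closed. It splits by Fact~\ref{fact: Delta}, since every member of $\Sigma\cup\{\sigma\}$ is an $\alpha$-cut. As $\dot\dB$ is $\xi_0$-cc, $\dX_0*\dot\dB$ factors as required. Let each $\tle_x$ be extension in the first coordinate only. Then (1) and (3) are clear. For (2), $\dB$ is $\xi_0$-cc after forcing with $\dX_0\times\dT$. So in that extension $\dot\zeta$ has fewer than $\xi_0$ possible values, and the set of these values lies in $V$.

In Case 2, $\dX=\dP_{<\gamma}\times\dX_1$, where $\dX_1$ is ${<}\mu$-closed and splits. So $\dX$ factors as required, by Lemma~\ref{lemma: absorb}. Let the last segment of $r_0$ before $\gamma$ be on $[\beta,\gamma)$. For $x<\nu_\gamma$ let $\alpha_x=\delta+1$, where $\delta\ge\beta$ is least with $x<\rho_\delta$. Let $\tle_x$ be the product of $\le_0^{\alpha_x}$ with the order of $\dX_1$. Then (1), (2) and (3) follow from Lemmas~\ref{lemma: closure}(2), \ref{lemma: bounding} and \ref{lemma: closure}(3), the last with Fact~\ref{fact: Delta}.
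\end{proof}

Suppose that a condition of $\dX\times\dC$ forces that a sequence $\vec a$ and a club $C$ witness that $\Sigma$ is $\mu$-approachable in $V[G_\dX][h]$. Work below it. Since $\dX$ factors at $\sigma$, in $V[G_\dX]$ the set $\Sigma$ is stationary and $\dC$ is $\sigma$-cc. So there is a limit point $\bar\sigma$ of $\Sigma$, belonging to $\Sigma$, such that the $\dC$-part of our condition lies in $\dC\uhr\bar\sigma$ and forces $\bar\sigma\in C$, and $\vec a\uhr\bar\sigma$ has a $\dC\uhr\bar\sigma$-name. Put
$$\dX'=\dX\times\dC\uhr\bar\sigma,\qquad\dT=\dC\uhr[\bar\sigma,\sigma),\qquad\xi^*=\min(\Sigma\setminus(\bar\sigma+1)).$$
As $\bar\sigma\notin I_\mu$, all coordinates of $\dT$ are at least $\xi^*$. The cardinal $\xi^*$ is preserved by $\dX'$, because $\dX$ factors at $\xi^*$ and $|\dC\uhr\bar\sigma|=\bar\sigma$.

A \emph{key} is a sequence $k=\langle(\zeta_x,\varepsilon_x)\mid x<\chi\rangle\in V$ of members of $\mu\times\bar\sigma$. For a set of ordinals $a$, let
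$$\dec(a,k)=\{x<\chi\mid\text{the $\zeta_x$th element of $a$ exists and is at least }\varepsilon_x\}.$$
There are $\bar\sigma$ keys. So in $V[G_{\dX'}]$ there are fewer than $\xi^*$ sets $\dec(a_\beta,k)$ with $\beta<\bar\sigma$. Hence we can fix $\eta<\xi^*$ and $r_0\in\dX'$ such that $(r_0,1_\dT)$ forces:
\begin{enumerate}
\item[(i)] $c_\eta\ne\dec(a_\beta,k)$ for all $\beta<\bar\sigma$ and all keys $k$;
\item[(ii)] in $V[G_{\dX'}][h]$ there is an increasing cofinal $F\colon\mu\to\bar\sigma$ with $F[\zeta]\in\{a_\beta\mid\beta<\bar\sigma\}$ for all $\zeta<\mu$.
\end{enumerate}
Choose the name $\dot F$ in the complete subalgebra generated by $G_{\dX'}$ and $h$, so that its value depends only on these two objects. Take the preorders $\tle_x$ for the $\dX$-part of $r_0$, and extend them to $\dX'$ by allowing any extension in $\dC\uhr\bar\sigma$. By Claim~\ref{claim: orders}(3), forcing with $\tle_x$ keeps $\bar\sigma$ regular.

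\begin{myclaim}\label{claim: coding}
Let $r\tle_0r_0$, $t\in\dT$ and $x<\chi$. There are $r'\tle_xr$, $t'\le t$, $\zeta<\mu$ and $\varepsilon<\bar\sigma$ such that
$$(r',t')\forces\text{``}x\in\dot c_\eta\leftrightarrow\dot F(\zeta)\ge\varepsilon\text{''}.$$
\end{myclaim}

\begin{proof}[Proof of claim]
Let $D_{\zeta,\varepsilon}$ be the set of $r'\tle_xr$ such that $(r',t')\forces\dot F(\zeta)<\varepsilon$ for some $t'\le t$. By Claim~\ref{claim: orders}(2), for each $\zeta<\mu$ the set $\bigcup_{\varepsilon<\bar\sigma}D_{\zeta,\varepsilon}$ is $\tle_x$-dense below $r$. Since forcing with $\tle_x$ keeps $\bar\sigma$ regular, there are $r_1\tle_xr$ and $\varepsilon<\bar\sigma$ such that $D_{\zeta,\varepsilon}$ is $\tle_x$-dense below $r_1$ for every $\zeta<\mu$.

Apply Claim~\ref{claim: orders}(2) to the least ordinal at which $\dot F$ is at least $\varepsilon$. As $\dot F$ is increasing, we get $r_2\tle_xr_1$, $t^1\le t$ and $\zeta<\mu$ with $(r_2,t^1)\forces\dot F(\zeta)\ge\varepsilon$. Then choose $r'\tle_xr_2$ and $t^0\le t$ with $(r',t^0)\forces\dot F(\zeta)<\varepsilon$.

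Extend $t^0$ and $t^1$ so that they are defined at the same positions $(\xi,i)$. Let $t'$ agree with $t$ at the positions of $t$, and at each of the other positions put the code
$$t'(\xi)(i)=(\eta,\,x,\,t^0(\xi)(i),\,t^1(\xi)(i)).$$
This is a condition because $\eta,x<\xi^*\le\xi$.

Let $G'\times g$ be generic and contain $(r',t')$. Let $l=1$ if $x\in c_\eta$, and $l=0$ otherwise. Change $g$ by writing $t^l$ in place of $t'$. This gives a generic containing $(r',t^l)$ with the same $G'$ and the same $h$, hence with the same $F$. So $F(\zeta)\ge\varepsilon$ if and only if $l=1$.
\end{proof}

Apply Claim~\ref{claim: coding} successively for all $x<\chi$. At limits and at the end, use Claim~\ref{claim: orders}(1) and the ${<}\mu$-closure of $\dC$. We obtain a key $k=\langle(\zeta_x,\varepsilon_x)\mid x<\chi\rangle$ and a condition below $(r_0,1_\dT)$ which forces $c_\eta=\dec(F[\zeta],k)$, where $\zeta=\sup_{x<\chi}(\zeta_x+1)<\mu$. This contradicts (i) and (ii).
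\end{proof}

\subsection{Singular cardinals}

\begin{mysen}\label{theorem: singular}
In $W$, $\AP_\nu$ fails for every singular cardinal $\nu<\theta$.
\end{mysen}

\begin{proof}
By Lemma~\ref{lemma: cardinals}, $\nu$ is a singular limit point of $K$ in $V$. Let $\tau$ and $d$ be as in Theorem~\ref{theorem: indestructible}. In each of two cases we choose a node $\mu\in K\cap(\tau,\nu)$ and take the set $E$ given by that theorem. Since $\mu'\le\mu^*$, the points of $E$ have cofinality $\mu$ in $W$. So it suffices to show that $E$ is not $\mu$-approachable in $V[G]$.

\smallskip
\textbf{Case $\rho_\gamma<\nu<\kappa_\gamma$ for some $\gamma$.} Then $\nu$ is a limit point of $K_\gamma$, and the subsets of $\nu^+$ in $V[G]$ lie in $V[G_{\le\gamma}]$. Choose $\mu\in K_\gamma\cap\nu$ above $\tau$ and $\rho_\gamma$. By \eqref{eq: factor}, we may replace $\dP_{\le\gamma}$ by $\dC*\dot\dB$, where $\dC=\dJ_\mu\times\dL_\gamma^{\ge\mu}$ and $\dot\dB$ is $\mu$-Knaster.

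Write $\dC=\dC_0\times\dC_1$, where $\dC_0$ consists of the collapses below $\mu^*$. Choose $\langle\sigma_i\mid i<\tau\rangle\in V_0$ increasing and cofinal in $K_\gamma\cap(\mu^*,\nu)$. For $i<\tau$ let $\dD_i$ be the part of $\dC_1$ formed by the factors $\Coll(\rho,\cdot)$ with $\rho\in[\sigma_i^-,\sigma_i)$, and let $\dD_\tau$ be the part with $\rho\ge\nu$. No limit of the $\sigma_i$ is regular, so $\dC_1$ is the full product of the $\dD_i$. By Fact~\ref{fact: Delta} it is $(\mu,\nu)$-graded. Thus $E$ is stationary after $\dC_1$, and also after $\dC$, because $|\dC_0|=\mu^*<\nu$.

In $V^\dC$ we have $E\s\cof(\mu)$ and $2^\mu\le\mu^*<\nu$. As $\dC$ is ${<}\mu$-closed, $E$ has no $d$-approachable points there. By Lemma~\ref{lemma: Knaster}, $E$ is not $\mu$-approachable after $\dC*\dot\dB$.

\smallskip
\textbf{Case $\nu=\nu_\gamma$ for a limit $\gamma$.} Choose $\beta_0<\gamma$ with $\tau<\rho_{\beta_0}$, and let $\mu=\rho_{\beta_0}^*$. By \eqref{eq: factor} and Lemma~\ref{lemma: Knaster}, $E$ has no $d$-approachable points in $V[G_{\le\beta_0}]$. Its points have cofinality $\mu$ there, and $V[G]$ has no further subsets of $\mu$. By Fact~\ref{fact: Shelah}(1), $E$ has no $d$-approachable points in $V[G]$. Also $2^\mu<\nu$ in $V[G]$. By Fact~\ref{fact: Shelah}(2), it remains to show that $\dP_{\le\gamma}$ keeps $E$ stationary.

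Let $p\in\dP_{\le\gamma}$ force that $\dot C$ is a club in $\nu^+$. We may assume that $p=(a,u,z)$, where $u$ is a segment on $[\beta,\gamma)$ with $\beta\ge\beta_0$, $a\in\dP_{\le\beta}$ and $z\in\dQ_\gamma$. Let $\dP^*$ be the set of $(a,u',z')$ with $u'\le_0^{\beta+1}u$ and $z'\le z$, ordered purely. By Lemma~\ref{lemma: closure}(3), $\dP^*$ is equivalent to a cone in the product of $\dQ_\gamma$ with the posets $\dL_\alpha[\rho_\alpha,\lambda)$ and with Cohen posets at $\rho_\alpha$ and $\rho_{\alpha+1}$, for $\beta<\alpha<\gamma$.

This product is $(\mu,\nu)$-graded. Indeed, take the $\sigma_i$ among the $\kappa_\delta$ with $\beta<\delta<\gamma$. Group the collapses as in the previous case, and put a Cohen poset at $\rho$ into $\dD_i$ when $\rho\in[\sigma_i^-,\sigma_i)$. If $\rho_\alpha<\kappa_\delta$, then $\alpha\le\delta$ and $\kappa_\delta\in K_\alpha$, so Fact~\ref{fact: Delta} gives the chain conditions.

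Let $G^*$ be $\dP^*$-generic over $V$. Then $E$ is stationary in $V[G^*]$. By Lemma~\ref{lemma: bounding}, for each $\xi<\nu^+$ there are $p_\xi\in G^*$ and $h(\xi)<\nu^+$ such that
$$p_\xi\forces_{\dP_{\le\gamma}}\dot C\cap(\xi,h(\xi))\ne\emptyset.$$
Take $\delta\in E$ closed under $h$, and a cofinal $x\s\delta$ of size ${<}\mu'$. Since $\dP^*$ is ${<}\mu'$-closed, the conditions $p_\xi$ for $\xi\in x$ have a lower bound in $G^*$. This condition extends $p$ and forces $\delta\in\dot C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
The model $W$ satisfies $\ZFC$ and lies between the original universe and a set-generic extension of it, so it is itself a generic extension. In $W$ the cardinal $\theta$ is inaccessible, and each uncountable cardinal below $\theta$ is a node or is singular. Now apply Theorems~\ref{theorem: regular} and~\ref{theorem: singular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
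A special $\kappa^+$-Aronszajn tree exists if and only if $\square^*_\kappa$ holds \cite{Jensen}, and $\square^*_\kappa$ implies $\AP_\kappa$ (see \cite{Eisworth}). By an observation of Rowbottom and Silver (see \cite{Mitchell}), there is a first-order sentence which has a model of type $(\kappa^+,\kappa)$ exactly when there is a special $\kappa^+$-Aronszajn tree. In the model of Theorem~\ref{ThmA} this happens only for $\kappa=\aleph_0$.
\end{proof}

\section{Discussion and Open Questions}\label{sec: discussion}

The proof refutes each instance of $\AP$ in a convenient outer model of $W$, and the outer model varies with the cardinal. This works because approachability is upward absolute. The existence of an Aronszajn tree is not, so the tree property would require branch lemmas for the quotients involved. We have not proved such lemmas.

\begin{myque}
Can the construction be modified so that every successor cardinal above $\aleph_1$ has the tree property?
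\end{myque}

Our model has no strongly inaccessible cardinals, but it has weakly inaccessible ones, namely the regular limits of nodes. Theorems~\ref{ThmA} and~\ref{ThmB} cover their successors, and say nothing about trees whose height is weakly inaccessible. These cardinals come from the hierarchy $\langle K_\alpha\mid\alpha<\theta\rangle$, which keeps the additional collapsing described in Lemma~\ref{lemma: absorb} away from the cardinals we need. A solution to Question~\ref{que: FM} along these lines would have to treat them or remove them.

\begin{myque}
Is it consistent that $\AP_\kappa$ fails for every uncountable $\kappa$ and there are no weakly inaccessible cardinals? Can $\aleph_{\omega^2}$ be a strong limit in such a model?
\end{myque}

Finally, we have made no attempt to optimize the hypothesis.

\begin{myque}
Does a proper class of supercompact cardinals suffice for the consistency of the failure of $\AP_\kappa$ at all uncountable $\kappa$?
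\end{myque}

\end{document}
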